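\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\w}{\mathsf{w}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}

\title[Coarse balanced separators and planar induced minors]{Coarse balanced separators\\ in graphs excluding a planar induced minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every planar graph~$H$, every graph without $H$ as an induced minor has a balanced separator contained in a bounded number of balls of bounded radius. This is the conjecture of Gartland and Lokshtanov on dominated balanced separators, with radius~$1$ relaxed to a constant depending on~$H$. The method also gives a Menger theorem for pairwise anticomplete paths, with the same relaxation. For the wheel with $\ell$ spokes, where Chudnovsky, Gollin, Krnc and Milani\v{c} obtained radius~$1$, we lower the number of dominating vertices from quadratic in~$\ell$ to $3(\ell-1)$, which is optimal up to a constant factor.
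\end{abstract}

\maketitle

\section{Introduction}

A \emph{balanced separator} of a graph~$G$ is a set of vertices whose deletion leaves only components with at most $|V(G)|/2$ vertices. By the Grid Minor Theorem~\cite{RS}, graphs that exclude a fixed planar graph as a minor have balanced separators of bounded size. Complete graphs show that this fails for \emph{induced minors}, which are obtained by vertex deletions and edge contractions only. Gartland and Lokshtanov~\cite{Gartland} proposed to measure a separator~$S$ instead by the size of a set~$X$ that \emph{dominates} it, meaning that $S\subseteq N[X]$.

\begin{conjecture}\label{conj}
If $H$ is planar, then there is an integer~$k$ such that all $H$-induced-minor-free graphs have balanced separators dominated by at most $k$ vertices.
\end{conjecture}

The conjecture has been verified for several families of graphs~$H$. These include paths and cycles~\cite{CPPT}, the graphs~$K_{2,t}$~\cite{DMS}, subdivided claws~\cite{CCLMS}, disjoint unions of long thetas~\cite{CMPRR}, and heeled caterpillars~\cite{CMPR}. Our starting point is the theorem of Chudnovsky, Gollin, Krnc and Milani\v{c}~\cite{CGKM} that it holds for the \emph{wheel}~$W_\ell$, which consists of an $\ell$-cycle and a vertex adjacent to all of it.

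The same authors point out a natural relaxation, in which closed neighbourhoods are replaced by balls of bounded radius. Following~\cite{NSS1}, we call a set \emph{$(k,r)$-centred} if it is contained in the union of at most $k$ balls of radius~$r$. To our knowledge, even for this relaxation, all previous bounds valid for every planar~$H$ grow polynomially with the order of the graph. We prove the relaxation in full.

\begin{theorem}\label{thm:main}
For every planar graph~$H$ there are integers $k$ and~$r$ such that every $H$-induced-minor-free graph has a $(k,r)$-centred balanced separator.
\end{theorem}

Large grids show that the conclusion fails for every non-planar~$H$. Theorem~\ref{thm:main} falls short of Conjecture~\ref{conj} in that $r$ depends on~$H$; the conjecture itself remains open. For wheels, we keep radius~$1$ and determine the order of magnitude of~$k$. The bound obtained in~\cite{CGKM} is $(\ell-1)^2$.

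\begin{theorem}\label{thm:wheel}
For $\ell\geq 3$, every $W_\ell$-induced-minor-free graph has a balanced separator dominated by at most $3(\ell-1)$ vertices. This is false with $\ell/4$ in place of $3(\ell-1)$.
\end{theorem}

We prove both upper bounds for vertex-weighted graphs.

\para{Further consequences}
Splitting recursively with Theorem~\ref{thm:main}, and adding each separator to all bags below it, gives every $n$-vertex $H$-induced-minor-free graph a tree-decomposition whose bags are $(k(1+\log_2 n),r)$-centred. Moreover, Conjecture~\ref{conj} holds for all planar~$H$ among graphs in which every ball of radius~$2$ is dominated by $c$ vertices, since there every ball of radius~$r$ is dominated by $c^{r-1}$ vertices.

Our lemmas also yield a version of Menger's Theorem that holds in all graphs. Two sets of vertices are \emph{anticomplete} if they are disjoint and no edge joins them.

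\begin{theorem}\label{thm:menger}
For every integer $q\geq1$ there are integers $k$ and~$r$ such that, for every graph~$G$ and all $A,B\subseteq V(G)$, either there are $q$ pairwise anticomplete paths from $A$ to~$B$, or some $(k,r)$-centred set separates $A$ from~$B$.
\end{theorem}

This is the weak coarse Menger conjecture for paths at pairwise distance at least~$2$. For distance at least~$3$ it is false, as shown by Nguyen, Scott and Seymour~\cite{NSS4}.

\para{Related work}
For arbitrary~$H$, Filtser, Karol, Le and Lehner~\cite{FKLL} found balanced separators dominated by $O_H(\sqrt{n\log n})$ vertices; see~\cite{BLPP} for an earlier bound with balls. When both a grid and $K_{t,t}$ are excluded as induced minors, Chudnovsky, Codsi, E~S and Lokshtanov~\cite{CCEL} obtained tree-decompositions whose bags are covered by polylogarithmically many balls of logarithmic radius. When a planar induced minor and an induced star are excluded, the tree-independence number is polylogarithmic~\cite{CCPR}. For graphs of bounded degree, Conjecture~\ref{conj} follows from a theorem of Korhonen~\cite{Korhonen}, and Hickingbotham, Illingworth, Micek and Walczak~\cite{HIMW} showed that the dependence on the degree is polynomial. Our proof uses none of these results.

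Abrishami et al.~\cite{ACKPPR} conjectured that centred balanced separators for all weightings force a tree-decomposition with centred bags. This would remove the factor $\log n$ above. The coarse grid conjecture of Georgakopoulos and Papasoglu~\cite{GP}, which concerns fat minors, fails already for $3$-fat minors~\cite{AD}. Theorem~\ref{thm:menger} was known for two paths~\cite{AHJKW,GP} and for bounded degree~\cite{GKL,HNST}; see~\cite{IMBBD} for recent work on its conjectured version with radius~$1$.

\para{Structure of the paper}
Section~\ref{sec:prelims} collects notation and standard tools. In Section~\ref{sec:main} we derive Theorem~\ref{thm:main} from our main lemma, which says that the absence of a centred separator is witnessed by a number of paths that does not depend on the radius. We reroute these paths so that they induce a graph of linear growth at a large scale, and in such a graph we turn minors of a suitable quotient into induced minors. The main lemma is proved in Section~\ref{sec:lemma}, Theorem~\ref{thm:wheel} in Section~\ref{sec:wheels}, and Theorem~\ref{thm:menger} in the appendix.

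\section{Preliminaries}\label{sec:prelims}

\para{Basic notions and notation}
Graphs are finite and simple, and $[n]=\{1,\dots,n\}$. We often identify a path, cycle or component with its vertex set. A set of vertices is \emph{connected} if it induces a connected subgraph. We write $d(u,v)$ for distance, and $N^r[X]$ for the set of vertices at distance at most~$r$ from~$X$. Thus $N[X]=N^1[X]$, and $N(X)=N[X]\setminus X$. A subscript indicates the graph when necessary. A \emph{ball of radius~$r$} is a set $N^r[v]$ with $v$ a vertex.

An \emph{$(A,B)$-path} is a path, possibly with one vertex, that starts in~$A$ and ends in~$B$. A set \emph{separates} $A$ from~$B$ if it meets all such paths.

\para{Weightings and balanced separators}
A \emph{weighting} of~$G$ is a function $\w\colon V(G)\to\mathbb{R}_{\geq0}$. A set is \emph{heavy} if it carries more than half of the total weight, and $S$ is a \emph{$\w$-balanced separator} if $G-S$ has no heavy component. Otherwise $G-S$ has exactly one heavy component, which we denote by~$\beta(S)$. Any two heavy sets intersect, so $\beta(S')\subseteq\beta(S)$ whenever $S\subseteq S'$ and both are defined.

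\para{Minors and induced minors}
A graph~$J$ is an induced minor of~$G$ exactly when there are disjoint non-empty connected sets $X_u\subseteq V(G)$, for $u\in V(J)$, such that an edge joins two of them, $X_u$ and~$X_v$, if and only if $uv\in E(J)$. This relation is transitive. Given a partition of~$V(G)$ into connected sets, its \emph{quotient} is the graph obtained by contracting each part to a vertex. We use the Grid Minor Theorem in the following form; see~\cite[Lemma~7.19]{Cygan} for the passage from treewidth to separators.

\begin{theorem}[\cite{RS}]\label{thm:grid}
For every planar graph~$H$ there is an integer $h\geq1$ such that every $H$-minor-free graph with a weighting~$\w$ has a $\w$-balanced separator of size at most~$h$.
\end{theorem}

\para{Voronoi cells}
Let $Z\subseteq V(G)$ be a linearly ordered set of \emph{sites}, each with an integer \emph{shift}~$\sigma(z)$, and put
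\[
g_z(v)\coloneqq d(v,z)+\sigma(z).
\]
Assign each vertex~$v$ at finite distance from~$Z$ to the first site~$z$ that minimises~$g_z(v)$. The vertices assigned to~$z$ form its \emph{Voronoi cell}.

\begin{observation}\label{obs:voronoi}
If the Voronoi cell of~$z$ contains~$v$, then it contains every shortest path from $v$ to~$z$.
\end{observation}

\begin{proof}
Let $u$ lie on such a path. Every site~$y$ satisfies
\[
g_y(u)\geq g_y(v)-d(u,v)\geq g_z(v)-d(u,v)=g_z(u),
\]
and the second inequality is strict if $y$ precedes~$z$.
\end{proof}

We also need the Lov\'asz Local Lemma.

\begin{lemma}[see~\cite{AS}]\label{lem:lll}
Suppose that each of finitely many events has probability at most~$\pi$ and is mutually independent of all but at most~$D$ of the others. If $e\pi(D+1)\leq1$, then with positive probability none of them occurs.
\end{lemma}

\section{The main theorem}\label{sec:main}

\subsection{Finding terminals}

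We first replace the weighting by a bounded set of vertices, whose size does not depend on the radius. The extremal choice below is the usual one for finding highly linked sets in graphs of large treewidth.

\begin{lemma}\label{lem:terminals}
Let $K,t,R$ be positive integers, and suppose that $G$ has no $(tK+t+K,20R)$-centred $\w$-balanced separator. Then there is a set~$T$ of $t$ vertices such that, for every set~$X$ of at most $K$ vertices, $\beta(N^R[X])$ contains all but at most $2K$ vertices of~$T$.
\end{lemma}

\begin{proof}
Throughout, $X$ denotes a set of at most $K$ vertices. Call a vertex~$y$ \emph{firm} if $y\in\beta(N^R[X])$ for every~$X$ with $d(y,X)>6R+3$. Let $Y$ be a maximal set of firm vertices at pairwise distance more than $12R+6$. Every vertex is within distance $6R+3$ of at most one member of~$Y$. So if $|Y|\geq t$, any $t$ members of~$Y$ form the required set.

Assume that $|Y|<t$. For a set~$M$ of at most $tK+K$ vertices, let
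\[
\beta_M\coloneqq\beta\bigl(N^{20R}[Y]\cup N^R[M]\bigr).
\]
Among the sets of at most $tK$ vertices, choose~$M$ with $|\beta_M|$ minimum. We claim that
\begin{equation}\label{eq:lean}
|M\cap N^{R+1}[\beta_{M\cup X}]|\geq tK-|X|\qquad\text{for every }X.
\end{equation}
Let $M'$ be the set on the left. The neighbours of $\beta_{M\cup X}$ lie in $N^{20R}[Y]\cup N^R[M'\cup X]$, so $\beta_{M'\cup X}=\beta_{M\cup X}\subseteq\beta_M$. If $|M'|+|X|<tK$, then adding a vertex of this component to $M'\cup X$ gives a better choice than~$M$. This proves~\eqref{eq:lean}. Taking $X=\emptyset$ shows that $|M|=tK$ and that every vertex of~$M$ has distance at least $19R>12R+6$ from~$Y$.

Let $T\subseteq M$ be a maximal subset with pairwise distances more than $4R+2$. Suppose that $|T|<t$. Then some $y\in T$ is within distance $4R+2$ of more than $K$ vertices of~$M$. By~\eqref{eq:lean}, for every~$X$ the ball $N^{5R+3}[y]$ meets $\beta_{M\cup X}\subseteq\beta(N^R[X])$. If $d(y,X)>6R+3$, this ball also avoids $N^R[X]$, and so lies in $\beta(N^R[X])$. Thus $y$ is firm, contrary to the maximality of~$Y$.

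Hence, after discarding vertices, we may assume that $|T|=t$. Given~$X$, all but at most $K$ vertices $z\in T$ are within distance $R+1$ of $\beta_{M\cup X}$, and all but at most $K$ satisfy $d(z,X)>2R+1$. If $z$ has both properties, then $N^{R+1}[z]$ meets $\beta(N^R[X])$ and avoids $N^R[X]$, so $z\in\beta(N^R[X])$.
\end{proof}

\subsection{Straightening paths}

Call a graph \emph{$(p,\rho)$-thin} if each of its balls of radius~$\rho$ has at most $p(2\rho+1)$ vertices. Any $p$ paths can be made to induce a thin graph by moving them a bounded distance. The second half of the proof borrows from Korhonen~\cite{Korhonen} the idea of sparsifying far-apart balls one colour class at a time.

\begin{lemma}\label{lem:straighten}
For all positive integers $p$ and~$\rho$ there is an integer~$R_0$ with the following property. For any paths $P_1,\dots,P_p$ in a graph~$G$, there are paths $Q_1,\dots,Q_p$ such that $Q_i$ has the same ends as~$P_i$ and lies in $N^{R_0}[P_i]$, and $G[Q_1\cup\dots\cup Q_p]$ is $(p,\rho)$-thin.
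\end{lemma}

\begin{proof}
We modify the paths in steps, keeping their ends. The \emph{support} is the set of vertices on the current paths. No step will add a vertex to the support.

We first bound the degrees. Enumerate the support as $v_1,\dots,v_n$, and call a neighbour~$v_{s'}$ of~$v_s$ \emph{later} if $s'>s$. For $s=1,\dots,n$, if $v_s$ is still in the support, treat each path containing at least three later neighbours of~$v_s$ as follows. Let $a$ and~$b$ be the first and last of these neighbours along the path. Replace the subpath between them by $av_sb$, and take a path with the same ends inside the resulting walk.

Only $v_s$ can be added to a path in step~$s$. So at that time the later neighbours of~$v_s$ on the $i$-th path belong to~$P_i$, and therefore the $i$-th path stays in~$N[P_i]$. If $v_s$ is in the support after step~$s$, it has at most $2p$ later neighbours there, and this remains true as the support shrinks.

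Now repeat the procedure on the new paths with the enumeration reversed. Afterwards the $i$-th path lies in~$N^2[P_i]$, and the support induces a graph~$F_0$ of maximum degree at most~$4p$.

Colour $F_0$ greedily with $c\coloneqq(4p+1)^{2\rho}$ colours so that distinct vertices of the same colour have distance more than~$2\rho$ in~$F_0$. Process its vertices one at a time, colour class by colour class. If the vertex~$z$ being processed is still in the support, let $B_z$ be the ball of radius~$\rho$ around~$z$ in the graph induced by the current support. In each path meeting~$B_z$, replace the subpath between its first and last vertices in~$B_z$ by a path of length at most~$2\rho$ in~$G[B_z]$. This leaves at most $p(2\rho+1)$ vertices of~$B_z$ in the support. If $z$ survives to the end, its ball of radius~$\rho$ in the final induced graph is contained in~$B_z$. So that graph is $(p,\rho)$-thin.

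The sets~$B_z$ of one colour class are disjoint. Hence a path is modified in~$B_z$ only if it met~$B_z$ before we began this class. Each class thus moves each path by at most~$2\rho$, and we may take $R_0\coloneqq2+2\rho c$.
\end{proof}

\subsection{Clean partitions}

A partition of the vertices of a graph~$F$ into \emph{cells} is \emph{$\rho$-clean} if each cell has a \emph{centre} such that the following holds: every vertex~$v$ is joined to the centre of its cell by a path~$L_v$ inside the cell, of length at most~$\rho$, such that $N_F[L_v]$ meets at most two cells. In particular, the cells are connected.

\begin{lemma}\label{lem:induced}
Let $\Gamma$ be the quotient of a $\rho$-clean partition of~$F$. Every connected minor of~$\Gamma$ with at least one edge is an induced minor of~$F$.
\end{lemma}

\begin{proof}
Such a minor arises by contractions from a subgraph~$J$ of~$\Gamma$ without isolated vertices, so it suffices to show that $J$ is an induced minor of~$F$. For each edge $CC'$ of~$J$, choose an edge $vv'$ of~$F$ with $v\in C$ and $v'\in C'$. Since $N_F[L_v]$ meets $C$ and~$C'$, it meets no other cell, and the same holds for~$N_F[L_{v'}]$. For $C\in V(J)$, let $X_C$ be the union of the paths~$L_v$ over all ends $v\in C$ of chosen edges. These sets are non-empty, connected and disjoint, and an edge joins $X_C$ to~$X_{C'}$ precisely when $CC'\in E(J)$.
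\end{proof}

We construct clean partitions as Voronoi partitions with random shifts. Such partitions were introduced by Miller, Peng and Xu~\cite{MPX}, and Filtser~\cite{Filtser} combined them with the Local Lemma to obtain sparse partitions of doubling graphs.

\begin{lemma}\label{lem:clean}
For every positive integer~$p$ there is a positive integer~$\rho$ such that every $(p,\rho)$-thin graph has a $\rho$-clean partition.
\end{lemma}

\begin{proof}
Let $s\coloneqq10^8p^4$ and $\rho\coloneqq6s$. Let $F$ be $(p,\rho)$-thin, so that its balls of radius~$6s$ have at most $13ps$ vertices. All distances below are taken in~$F$.

Let $Z$ be a maximal set of vertices at pairwise distance more than~$s$, and let $Z_v\coloneqq Z\cap N^{3s}[v]$. If $|Z_v|\geq2$, the balls $N^{s/2}[z]$ with $z\in Z_v$ are disjoint, have more than $s/2$ vertices each, and lie in $N^{6s}[v]$. Hence $|Z_v|\leq26p$ for every~$v$.

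Give the sites $z\in Z$ independent uniformly random shifts in~$[s]$. Let $E_v$ be the event that some distinct $x,y,z\in Z_v$ satisfy $|g_x(v)-g_z(v)|\leq2$ and $|g_y(v)-g_z(v)|\leq2$. Its probability is at most $(26p)^3(5/s)^2$. It depends only on the shifts in~$Z_v$, so it is mutually independent of the events~$E_u$ with $d(u,v)>6s$. As
\[
e\cdot(26p)^3(5/s)^2\cdot13ps<1,
\]
Lemma~\ref{lem:lll} provides shifts for which no $E_v$ occurs.

Take the non-empty Voronoi cells, with their sites as centres. Let $v$ be in the cell of~$z$, and let $L_v$ be a shortest path from $v$ to~$z$. It lies in the cell by Observation~\ref{obs:voronoi}. The maximality of~$Z$ gives $g_z(v)\leq2s$, so $L_v$ has length at most~$\rho$. If some $u\in L_v$ has a neighbour~$u'$ in the cell of $y\neq z$, then $g_y(u')\leq g_z(u')\leq g_z(u)+1$, and so
\[
g_z(v)\leq g_y(v)\leq d(v,u)+1+g_y(u')\leq g_z(v)+2.
\]
In particular $y,z\in Z_v$. Since $E_v$ does not occur, there is at most one such~$y$.
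\end{proof}

\subsection{Proof of the main theorem}

Here is the weighted form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:weighted}
For every planar graph~$H$ there are integers $k$ and~$r$ such that every $H$-induced-minor-free graph with a weighting~$\w$ has a $(k,r)$-centred $\w$-balanced separator.
\end{theorem}

The remaining ingredient is the following lemma, proved in Section~\ref{sec:lemma}. It is essential that $K$ and~$m$ do not depend on~$R$, because we choose $R$ after fixing the number of paths.

\begin{lemma}\label{lem:main}
For every positive integer~$h$ there are positive integers $K$, $\lambda$ and~$m$ such that, for every graph~$G$, all $A,B\subseteq V(G)$ and every integer $R\geq1$, either
\begin{itemize}
\item some $(K,\lambda R)$-centred set separates $A$ from~$B$, or
\item there is a family of at most $m$ $(A,B)$-paths such that every $(h,R)$-centred set is disjoint from one of them.
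\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Every planar graph is an induced subgraph of a connected planar graph with at least one edge, so we may assume that $H$ is such a graph. Take $h$ from Theorem~\ref{thm:grid}, and then $K,\lambda,m$ from Lemma~\ref{lem:main}. Put $t\coloneqq6K+3$ and $p\coloneqq4^tm+t$. Take $\rho$ from Lemma~\ref{lem:clean} and $R_0$ from Lemma~\ref{lem:straighten}, and set
\[
R\coloneqq\rho+R_0,\qquad k\coloneqq tK+t+K,\qquad r\coloneqq20\lambda R.
\]

Suppose that $G$ is $H$-induced-minor-free and has no $(k,r)$-centred $\w$-balanced separator. Let $T$ be given by Lemma~\ref{lem:terminals}, applied with radius~$\lambda R$. Any two sets $A,B\subseteq T$ of size $2K+1=t/3$ both meet $\beta(N^{\lambda R}[X])$ whenever $|X|\leq K$. So the second outcome of Lemma~\ref{lem:main} holds for them; let $\mathcal P_{A,B}$ be the resulting family.

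These families, together with the one-vertex paths on~$T$, contain at most $p$ paths. Apply Lemma~\ref{lem:straighten} to them, and let $F$ be the subgraph of~$G$ induced by the new paths. Then $T\subseteq V(F)$, and $F$ has a $\rho$-clean partition by Lemma~\ref{lem:clean}. Its quotient is $H$-minor-free by Lemma~\ref{lem:induced}. Give each cell~$C$ the weight $|C\cap T|$. By Theorem~\ref{thm:grid}, there is a union~$S$ of at most $h$ cells such that each component of $F-S$ contains at most $t/2$ vertices of~$T$.

We can split $V(F)\setminus S$ into anticomplete sets $V_1,V_2$, each containing at most $2t/3$ vertices of~$T$. Indeed, add components to~$V_1$ in decreasing order of the number of vertices of~$T$ they contain, until $|V_1\cap T|\geq t/3$ or none is left. Choose $A\subseteq T\setminus V_2$ and $B\subseteq T\setminus V_1$ of size~$t/3$. Then $S$ separates $A$ from~$B$ in~$F$.

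Let $X$ be the set of centres of the cells in~$S$, so that $|X|\leq h$ and $S\subseteq N_G^\rho[X]$. Some $P\in\mathcal P_{A,B}$ avoids $N_G^R[X]$. The path that replaced~$P$ is an $(A,B)$-path in~$F$ contained in $N_G^{R_0}[P]$. It therefore avoids~$S$, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:lemma}

We choose the paths in $h+1$ rounds. In each round we divide a neighbourhood of the earlier paths into cells, and find many paths no two of which share a cell. A small ball may meet all paths of the first round that it meets at all, but only few paths of each later round. So $h$ balls cannot destroy all rounds.

For $j=1,\dots,h+1$ define
\[
c_j\coloneqq\sum_{i=1}^{j-1}(2\cdot5^{j-i}+3)\,n_i,\qquad n_j\coloneqq hc_j+1,
\]
and let $K\coloneqq n_{h+1}$, $m\coloneqq n_1+\dots+n_{h+1}$ and $\lambda\coloneqq2\cdot5^h$. We start with balls of radius~$1$.

\begin{lemma}\label{lem:unit}
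If no $(K,5^h)$-centred set separates $A$ from~$B$ in~$G$, then there is a family of at most $m$ $(A,B)$-paths such that, for every set~$X$ of at most $h$ vertices, one of them avoids~$N[X]$.
\end{lemma}

\begin{proof}
In round $j\in[h+1]$ we choose a list of $n_j$ $(A,B)$-paths, repetitions allowed, and denote the union of their vertex sets by~$D_j$. Given the earlier rounds, let
\[
U_j\coloneqq\bigcup_{i<j}N^{5^{j-i}}[D_i].
\]
Take $D_1\cup\dots\cup D_{j-1}$ as the set of sites. The \emph{level} of a site~$z$ is the least~$i$ with $z\in D_i$, and we give a site of level~$i$ the shift~$-5^{j-i}$. Thus $v\in U_j$ if and only if $g_z(v)\leq0$ for some site~$z$. The \emph{$j$-cells} are the non-empty intersections of the Voronoi cells with~$U_j$. They partition~$U_j$. By Observation~\ref{obs:voronoi}, a $j$-cell with site~$z$ of level~$i$ is connected, contains~$z$, and lies in $N^{5^{j-i}}[z]$.

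Contract each $j$-cell to a vertex of capacity~$1$, and give all other vertices capacity~$n_j$. A set of total capacity less than~$n_j$ corresponds to a union of fewer than $K$ cells, which is $(K,5^h)$-centred and so does not separate $A$ from~$B$. By Menger's Theorem with vertex capacities, and since the cells are connected, $G$ has a list of $n_j$ $(A,B)$-paths such that each $j$-cell meets at most one of them. For round~$j$, choose such a list of minimum total length.

\begin{claim}\label{clm:geodesic}
A ball of radius~$a$ that is disjoint from~$U_j$ contains at most $(2a+1)n_j$ vertices of~$D_j$.
\end{claim}

Otherwise some path of round~$j$ has more than $2a+1$ vertices in the ball. Replacing the subpath between the first and last of them by a path of length at most~$2a$ inside the ball shortens it without meeting a new cell. This proves the claim.

\begin{claim}\label{clm:fewcells}
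For every vertex~$x$, the set $N[x]$ meets at most $c_j$ of the $j$-cells.
\end{claim}

Fix $i<j$ and put $a\coloneqq5^{j-i}$. Every site of level~$i$ whose $j$-cell meets $N[x]$ lies in $N^{a+1}[x]$. Suppose that $z$ is such a site. Let $i'<i$ and $y\in D_{i'}$. As $z$ lies in its own cell,
\[
-a=g_z(z)\leq g_y(z)\leq d(z,y)-5^{j-i'}.
\]
Both $a$ and $5^{i-i'}$ are at most $5^{j-i'-1}$, and $2<5^{j-i'-1}$. Hence
\[
d(x,y)\geq5^{j-i'}-2a-1>5^{i-i'}+a+1.
\]
It follows that $N^{a+1}[x]$ is disjoint from~$U_i$. By Claim~\ref{clm:geodesic}, it contains at most $(2a+3)n_i$ sites of level~$i$. Summing over~$i$ proves the claim.

Now let $|X|\leq h$. For $x\in X$, let $i(x)$ be the least~$i$ such that $N[x]$ meets~$D_i$, or $\infty$ if there is none. Choose $j\in[h+1]$ different from every~$i(x)$. If $i(x)>j$, then $N[x]$ meets no path of round~$j$. If $i(x)<j$, then $N[x]\subseteq N^2[D_{i(x)}]\subseteq U_j$, so by Claim~\ref{clm:fewcells} it meets at most $c_j$ paths of round~$j$. Since $n_j>hc_j$, some path of round~$j$ avoids~$N[X]$.
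\end{proof}

We change the scale by passing to a graph power, as in~\cite{DHIM,ACKPPR}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $G'$ be the graph on~$V(G)$ in which distinct vertices are adjacent if their distance in~$G$ is at most~$2R$. A $(K,5^h)$-centred set separating $A$ from~$B$ in~$G'$ is $(K,\lambda R)$-centred in~$G$ and separates $A$ from~$B$ there too. If there is no such set, apply Lemma~\ref{lem:unit} to~$G'$. For each resulting path~$P'$, replace its edges by shortest paths of~$G$, and take an $(A,B)$-path~$P$ in the walk obtained. Then $P\subseteq N_G^R[P']$. So if $P'$ avoids $N_{G'}[X]=N_G^{2R}[X]$, then $P$ avoids $N_G^R[X]$.
\end{proof}

\section{Wheels}\label{sec:wheels}

We use two facts proved by Chudnovsky, Gollin, Krnc and Milani\v{c}.

\begin{lemma}[{\cite[Observation~2.1 and Lemma~3.3]{CGKM}}]\label{lem:cgkm}
Let $G$ be a graph with a weighting~$\w$, and let $\ell\geq3$.
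\begin{enumerate}
\item[\textup{(a)}] If $G$ is $W_\ell$-induced-minor-free and $C$ is an induced cycle, then $|N(D)|\leq\ell-1$ for every component~$D$ of $G-C$.
\item[\textup{(b)}] Either some $\w$-balanced separator is dominated by at most two vertices, or $N[C\cup\{u\}]$ is a $\w$-balanced separator for some induced cycle~$C$ and vertex~$u$.
\end{enumerate}
\end{lemma}

The next proof begins as in~\cite{CGKM}, and the cycle~$C'$ in it plays the role of a wedge there. The gain comes from considering maximal small arcs.

\begin{theorem}\label{thm:wheelweighted}
For $\ell\geq3$, every $W_\ell$-induced-minor-free graph~$G$ with a weighting~$\w$ has a $\w$-balanced separator dominated by at most $3(\ell-1)$ vertices.
\end{theorem}

\begin{proof}
Suppose not. Call a set~$I$ \emph{small} if $I\cap\beta(S_I)=\emptyset$ for some set~$S_I$ of at most $\ell-1$ vertices, and fix one such~$S_I$. If $S_I\subseteq X$ and $|X|\leq3(\ell-1)$, then $\beta(N[X])$ lies in $\beta(S_I)$ and has no neighbour in~$S_I$. Consequently,
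\begin{equation}\label{eq:small}
\beta(N[X])\cap N[I]=\emptyset.
\end{equation}

Take $C$ and~$u$ from Lemma~\ref{lem:cgkm}(b). The cycle~$C$ is not small, since otherwise $\beta(N[S_C\cup\{u\}])$ would avoid $N[C\cup\{u\}]$ by~\eqref{eq:small}. If $G-C$ had a heavy component~$D$, then $N(D)$ would show that $C$ is small, by Lemma~\ref{lem:cgkm}(a). So every heavy connected set meets~$C$.

An \emph{arc} is the vertex set of a path in~$C$. Every one-vertex arc is small, so every vertex of~$C$ lies in an inclusion-wise maximal small arc.

\begin{claim}\label{clm:arcs}
If $I$ and~$I'$ are maximal small arcs, then $B\coloneqq\beta(N[S_I\cup S_{I'}])$ meets only one component of $C-(I\cup I')$.
\end{claim}

Otherwise $I$ and~$I'$ are disjoint, $C-(I\cup I')$ has two components $A_1$ and~$A_2$, and $B$ meets both. Let $Q$ be the interior of a shortest $(A_1,A_2)$-path in~$B$. It is non-empty because $C$ is induced. By~\eqref{eq:small}, it is disjoint from~$C$ and anticomplete to $I\cup I'$. Walk along~$C$ from~$I$ in both directions, stopping at the first vertices $a_1\in A_1$ and $a_2\in A_2$ with a neighbour in~$Q$. Let $J\supsetneq I$ and $J'\supsetneq I'$ be the two arcs with ends $a_1$ and~$a_2$.

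Together with a shortest path from $a_1$ to~$a_2$ through~$Q$, the arc~$J$ forms an induced cycle~$C'$. Let $D$ be the component of $G-C'$ containing $C-J$. Then $|N(D)|\leq\ell-1$ and $J'\subseteq N[D]$. If $\beta(N(D))=D$, then $J$ is small, and otherwise $J'$ is small. Either case contradicts maximality, which proves the claim.

Fix a maximal small arc~$I$ and write the path $C-I$ as $v_1\dots v_n$. Let $I_j$ be a maximal small arc containing~$v_j$, and let $B_j\coloneqq\beta(N[S_I\cup S_{I_j}])$. By~\eqref{eq:small} and Claim~\ref{clm:arcs}, the non-empty set $B_j\cap C$ lies either in $\{v_i: i>j\}$ or in $\{v_i:i<j\}$. The former holds for $j=1$ and the latter for $j=n$. So for some~$j$ the former holds for~$j$ and the latter for $j+1$, and then $B_j\cap B_{j+1}$ avoids~$C$. But it contains the heavy connected set $\beta(N[S_I\cup S_{I_j}\cup S_{I_{j+1}}])$, a contradiction.
\end{proof}

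\begin{proof}[Proof of Theorem~\ref{thm:wheel}]
Only the lower bound remains. Subdivide every edge of~$K_\ell$ twice. The resulting graph has $\ell^2$ vertices, at most $\ell$ of which have degree at least~$3$, so it has no $W_\ell$ minor. Let $|X|\leq\ell/4$. At least $3\ell/4$ original vertices lie outside~$N[X]$, and the subdivided clique on them avoids~$N[X]$. It is connected and has at least $9\ell^2/16$ vertices, so no subset of $N[X]$ is a balanced separator.
\end{proof}

\appendix

\section{Menger's Theorem for anticomplete paths}

\begin{proof}[Proof of Theorem~\ref{thm:menger}]
Take $K,\lambda,m$ from Lemma~\ref{lem:main} with $h=3q$. Take $\rho$ and~$R_0$ from Lemmas~\ref{lem:clean} and~\ref{lem:straighten} with $p=m$, and put $R\coloneqq\rho+R_0$, $k\coloneqq K$ and $r\coloneqq\lambda R$.

Suppose that no $(k,r)$-centred set separates $A$ from~$B$. Apply Lemma~\ref{lem:straighten} to the paths given by Lemma~\ref{lem:main}. The new paths induce a subgraph~$F$ with a $\rho$-clean partition. As in the proof of Theorem~\ref{thm:weighted}, every union of at most $3q$ cells is avoided by one of the new paths. By Menger's Theorem, the quotient contains $3q$ disjoint paths from cells meeting~$A$ to cells meeting~$B$.

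For each such path~$J$, choose $a\in A$ in its first cell, $b\in B$ in its last cell, and an edge of~$F$ between each two consecutive cells. Let $Y_J$ be the union of $L_a$, $L_b$ and the paths~$L_v$ for all ends~$v$ of the chosen edges. Then $Y_J$ is connected and lies in the cells of~$J$, so the sets~$Y_J$ are disjoint and each contains an $(A,B)$-path.

If $v$ is an end of a chosen edge, then $N_F[L_v]$ meets only cells of~$J$. Each of $N_F[L_a]$ and $N_F[L_b]$ meets at most one further cell. Hence each $Y_J$ has an edge to at most two of the other sets, and we can greedily select $q$ of them that are pairwise anticomplete in~$F$. Since $F$ is an induced subgraph, they are also pairwise anticomplete in~$G$.
\end{proof}

\end{document}
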